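\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\renewcommand{\mathcal}{\mathscr}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\Q}{\mathrm{Q}}
\newcommand{\1}{{\bf 1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\e}{\epsilon}
\newcommand{\err}{\mathfrak{e}}
\newcommand{\Var}{\mathrm{Var}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{\sc The non-linear stochastic heat equation on the circle: Hitting probabilities and cover time in the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
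We study a system of six non-linear stochastic heat equations on the unit circle, with Lipschitz coefficients and multiplicative space-time white noise. Six is the critical dimension for hitting points. We determine the exact asymptotics of the probability that the solution hits a small ball. For periodic coefficients, we prove that the time it needs to come within distance $\e$ of every point of the torus is almost surely asymptotic to an explicit multiple of $\log^2(1/\e)$. We also find the size and the location of the set that is visited last.
\end{abstract}

{\it\noindent AMS subject classifications:} Primary: 60H15, 60J45; Secondary: 60G17, 60G60.

\section{Introduction and main results}

Let $S^1=\R/2\pi\Z$, and let $\dot W$ be a vector of $d$ independent space-time white noises on $\R_+\times S^1$. This paper concerns the system
\begin{equation}\label{eq}
\frac{\partial u}{\partial t}(t,x)=\Delta_xu(t,x)+b(u(t,x))+\sigma(u(t,x))\dot W(t,x),\qquad t>0,\ x\in S^1,
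\end{equation}
with $u(0,x)=0$, under the following hypothesis.
\begin{itemize}
\item[(H)] The maps $b:\R^d\to\R^d$ and $\sigma:\R^d\to\R^{d\times d}$ are bounded and Lipschitz, and $\sigma$ has a bounded inverse.
\end{itemize}
There is a unique continuous mild solution \cite{Walsh}. It describes the motion of a closed random string \cite{Funaki}.

For additive noise that is fractional in time, Nualart and Viens \cite{NV}, following \cite{DKN07}, bounded the probability of hitting a set $A$ from below by $\mathrm{Cap}_{d-\beta}(A)$ and from above by $\mathcal H_{d-\beta}(A)$. For white noise, $\beta=6$. They left open the critical case $d=\beta$, where the upper bound is infinite for every ball. For Gaussian solutions, polarity of points in the critical dimension was proved in \cite{MT,DMX17}; see \cite{HLX} for recent progress.

Less is known about \eqref{eq}. The first hitting estimates \cite{DKN09} lose an arbitrarily small amount in both indices. This loss was removed from the lower bound in \cite{DP}, and from the upper bound, for a class of systems, in \cite{DNP}. For $d=6$, Dalang, Mueller and Xiao \cite{DMX21} proved that almost every point is polar. These results do not say how likely the critical string is to approach a point, or how long it takes to do so.

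For planar Brownian motion, which is also critical, both questions have precise answers. Spitzer \cite{Spitzer} found the asymptotic probability of hitting a small disc. Dembo, Peres, Rosen and Zeitouni \cite{DPRZ} proved that the $\e$-cover time of the unit torus is asymptotic to $\frac2\pi\log^2(1/\e)$; see \cite{BK,DRZ} for refinements. We prove the corresponding theorems for \eqref{eq}.

From now on $d=6$. For the cover time we also assume:
\begin{itemize}
\item[(P)] The maps $b$ and $\sigma$ are $\Z^6$-periodic.
\end{itemize}
The string then moves on $\T=\R^6/\Z^6$. The letter $\V$ stands for $\R^6$ or, under (P), for $\T$. For $z\in\V$ put
\[
D_z(t)=\min_{x\in S^1}|u(t,x)-z|,\qquad \mathcal T(z,\e)=\inf\{t\ge0:D_z(t)\le\e\}.
\]
We shall see that $u(t,x)$ has a continuous positive density $p_{t,x}$ on $\V$. With $\xi$ a standard normal variable, define
\begin{equation}\label{gamma}
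\gamma=\frac{2}{\pi^3}\int_\R\frac{dy}{(\E|y+\xi|)^3},\qquad \gamma_z=\frac{\gamma}{|\det\sigma(z)|}.
\end{equation}

\begin{thm}\label{t1}
Assume \textnormal{(H)}. For all $z\in\V\setminus\{0\}$ and $T>0$,
\[
\lim_{\e\to0}\ \log(1/\e)\,\P\{\mathcal T(z,\e)\le T\}=\frac{|\det\sigma(z)|}{\gamma}\int_0^T\!\!\int_{S^1}p_{t,x}(z)\,dx\,dt.
\]
\end{thm}

Under (P), the string has a unique invariant law modulo $\Z^6$. Its one-point marginal has a continuous positive density $m$ on $\T$ (Appendix \ref{aerg}). Set
\[
w(z)=\frac{2\pi}{\gamma}\,m(z)\,|\det\sigma(z)|,\qquad w_*=\min_\T w.
\]
Our main result is the following. Here $\lambda_6$ is Lebesgue measure, and $\dim_{\rm H}$ and $\overline{\dim}_{\rm M}$ are the Hausdorff and upper Minkowski dimensions.

\begin{thm}\label{t2}
Assume \textnormal{(H)} and \textnormal{(P)}.
\begin{itemize}
\item[\textnormal{(a)}] Almost surely,
\[
\lim_{\e\to0}\frac{\sup_{z\in\T}\mathcal T(z,\e)}{\log^2(1/\e)}=\frac6{w_*}.
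\]
\item[\textnormal{(b)}] If $0<\theta<6/w_*$, then almost surely, as $\e\to0$,
\[
\lambda_6\{z\in\T:\mathcal T(z,\e)>\theta\log^2(1/\e)\}=\e^{\theta w_*+o(1)}.
\]
\item[\textnormal{(c)}] For every non-empty compact set $A\subset\T$, almost surely,
\[
\frac{\dim_{\rm H}A}{\max_Aw}\le\liminf_{\e\to0}\frac{\sup_A\mathcal T(\cdot,\e)}{\log^2(1/\e)}
\le\limsup_{\e\to0}\frac{\sup_A\mathcal T(\cdot,\e)}{\log^2(1/\e)}\le\frac{\overline{\dim}_{\rm M}A}{\min_Aw}.
\]
\end{itemize}
\end{thm}

\begin{rem}
\begin{itemize}
\item[(a)] The coefficients need not be differentiable, and the components of $u$ may be coupled.
\item[(b)] The proofs use the Markov property in time. Multiplicative noise that is fractional in time is not covered.
\end{itemize}
\end{rem}

\begin{cor}\label{c1}
Assume \textnormal{(H)} and \textnormal{(P)}.
\begin{itemize}
\item[\textnormal{(a)}] For $z\ne0$, the variable $w(z)\mathcal T(z,\e)/\log(1/\e)$ converges in law to a standard exponential variable.
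\item[\textnormal{(b)}] Let $O$ be an open set containing $\{w=w_*\}$. Almost surely, for all small $\e$, the last points to be $\e$-covered lie in $O$.
\end{itemize}
\end{cor}

Two examples show the role of the coefficients.
\begin{itemize}
\item If $b=0$ and $\sigma$ is constant, then $m\equiv1$ by translation invariance, and the limit in Theorem \ref{t2}(a) is $3\gamma/(\pi|\det\sigma|)$.
\item If $\sigma(z)=s(z)\,\mathrm{Id}$ with $s>0$, then the last points concentrate near the minima of $m\,s^6$, which need not be minima of $m$.
\end{itemize}

The difficulty is that the solution is close to a Gaussian field only between a scale $r$ and roughly $r^2$, whereas our constants are built from all scales between $1$ and $\e$. Moreover, $D_z$ is not a Markov process. We therefore work with the Green function of the whole curve $u(t,\cdot)$. We show that, outside an event of small probability, it equals $\gamma_z\log(1/D_z(t))$ to leading order at \emph{all} the relevant times when the string is near $z$. This is a law of large numbers over scales, and it implies that $\log D_z$ obeys the gambler's ruin formula.

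Several ingredients come from earlier work. Freezing the coefficients is used in \cite{DMX21}, in \cite{FP} to construct densities, and in \cite{KLPX} to control the occupation of small balls by the string. Counting excursions between concentric spheres, together with a truncated second moment, is the method of \cite{DPRZ}. Ergodicity is obtained by asymptotic coupling, as in \cite{HMS}.

Section 2 contains the Gaussian approximation and the density estimates. Section 3 deals with the Green function, and Section 4 proves the results above. Gaussian computations, positivity and ergodicity are left to the Appendix. The constants $c,C>0$ may vary between occurrences, and all estimates are uniform in $z$ unless stated otherwise.

\section{Regularity and densities of the solution}

We write $\P_f$ for the law of the solution started from a continuous curve $f:S^1\to\R^6$, and $u(t)$ for $u(t,\cdot)$. This process is strong Markov. All martingales in the filtration $(\F_t)$ of the noise have continuous versions. The symbol $G_t$ denotes both the heat kernel on $S^1$ and its semigroup.

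\subsection{Modulus of continuity}

Put $\rho(t,x)=|t|^{1/4}\vee|x|^{1/2}$, $\omega(r)=r(1+\log^+(1/r))$, and
\[
[f]=\sup_{x\ne x'}\frac{|f(x)-f(x')|}{\omega(|x-x'|^{1/2})},\qquad
\|u\|=\sup\frac{|u(t,x)-u(t',x')|}{\omega(\rho(t-t',x-x'))}.
\]
The second supremum is over distinct points of $[0,3]\times S^1$. A stochastic convolution with bounded integrand has sub-Gaussian increments with parameter $C\rho$. Hence chaining gives
\begin{equation}\label{mod}
\P_f\{\|u\|>C[f]+y\}\le Ce^{-cy^2}.
\end{equation}
We shall also use the heat kernel bounds $|G_tf-f|\le C[f]\,\omega(t^{1/4})$ and
\begin{equation}\label{heat}
|G_tf(x)-G_{t'}f(x')|\le C[f]\,\omega(R)\Big(\frac{|x-x'|}{R^2}+\frac{|t-t'|}{R^4}\Big),\qquad t,t'\ge R^4/2.
\end{equation}

Fix $\kappa=1/100$ and a large constant $C_0$. We say that $R$ is \emph{small for $f$} if $C_0(1+[f])\le R^{-\kappa}$. Let $\err(R)$ denote any quantity that is $O(\exp(-cR^{-2\kappa}))$; such a quantity absorbs powers of $1/R$. If $R$ is small for $f$, then $\P_f\{\|u\|>R^{-\kappa}\}=\err(R)$. We write
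\[
A\simeq_RB\quad\text{if}\quad |A-B|\le CR^\kappa B+\err(R).
\]

\subsection{Freezing the coefficients}

Let $Z$ be the scalar solution of the linear equation, with $b=0$, $\sigma=1$ and $Z(0)=0$. Put $a(t)=\Var Z(t,x)$, so that $a(t)\sim\sqrt{t/2\pi}$ as $t\to0$. Let $\phi^z_r(y)$ be the density on $\V$, evaluated at $z$, of a Gaussian vector with mean $y$ and covariance $a(r^4)\sigma(z)\sigma(z)^{\sf T}$. Set
\[
\Phi^z_r(f,x)=\phi^z_r(G_{r^4}f(x)).
\]
Let $r\le1$ and let $\lambda$ be large. If $|y-y'|+|z-z'|\le r\lambda^{-2}$ and $|z-z'|+|r'/r-1|\le\lambda^{-3}$, then
\begin{equation}\label{K}
\phi^{z'}_{r'}(y')=(1+O(1/\lambda))\,\phi^z_r(y)+O(r^{-6}e^{-c\lambda^2}).
\end{equation}
To see this, compare the exponents when $|y-z|\le\lambda r$, and bound both kernels otherwise. On $\T$, do so for each lift.

The solution frozen at $z$ from time $s$ is
\[
v^{s,z}(t,x)=G_{t-s}u(s)(x)+\sigma(z)\int_s^t\!\!\int_{S^1}G_{t-t'}(x-y)\,W(dt',dy).
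\]
Given $\F_s$, it is Gaussian, and the density of $v^{s,z}(s+r^4,x)$ at $z$ is $\Phi_r^z(u(s),x)$.

\begin{lem}\label{freeze}
Let $R$ be small for $f$, let $r\in[R^{7/4},R]$, and let $0\le s\le t\le t+\tau\le(s+2R^4)\wedge3$. For fixed $x$ and $z$, outside an event of $\P_f$-probability $\err(R)$,
\[
\phi_r^z\big(G_\tau u(t)(x)\big)\simeq_R\phi_r^z\big(G_\tau v^{s,z}(t)(x)\big).
\]
\end{lem}

\begin{proof}
Outside an event of probability $\err(R)$, we have $\|u\|\le R^{-\kappa}$, and both arguments lie within $CR^{1-2\kappa}$ of $u(s,x)$. If $|u(s,x)-z|>R^{1-3\kappa}$, both sides are then $\err(R)$.

Suppose that $|u(s,x)-z|\le R^{1-3\kappa}$. The arguments differ by $O(R^4)$ plus
\[
\int_s^t\!\!\int_{S^1}G_{t+\tau-t'}(x-y)\,[\sigma(u(t',y))-\sigma(z)]\,W(dt',dy).
\]
Stop this integral when the seminorm of $u$ on $[0,t']\times S^1$ exceeds $R^{-\kappa}$. Since $\sigma$ is Lipschitz, the stopped quadratic variation is at most $CR^{4-6\kappa}$. The difference of the arguments is therefore at most $R^{2-4\kappa}\le rR^{2\kappa}$, except with probability $\err(R)$. Apply \eqref{K} with $\lambda=R^{-\kappa}$.
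\end{proof}

\subsection{Density estimates}

\begin{lem}\label{dens}
Let $0<t\le3$ and $[f]<\infty$. Under $\P_f$, the vector $u(t,x)$ has a density $p_{t,x}(f,\cdot)$ on $\V$, and
\begin{equation}\label{pbound}
p_{t,x}(f,z)\le C(1+[f])^{600}\,t^{-3/2}.
\end{equation}
The density is continuous in $(f,z)$, for the uniform topology, on sets where $[f]$ is bounded. If $R\le t^{1/4}$ is small for $f$, then
\begin{equation}\label{papprox}
p_{t,x}(f,z)\simeq_R\E_f\,\Phi_R^z(u(t-R^4),x).
\end{equation}
In particular, $p_{R^4,x}(f,z)\simeq_R\Phi^z_R(f,x)$.
\end{lem}

\begin{proof}
Let $p^R(z)$ be the right-hand side of \eqref{papprox}. Put $s=t-R^4$ and $r=R^{3/2}$. Then
\[
\E_f[\Phi^z_r(v^{s,z}(t-r^4),x)\mid\F_s]=\Phi_R^z(u(s),x),
\]
so Lemma \ref{freeze} gives $p^{r}\simeq_Rp^R$. Iterating along $R_j=R^{(3/2)^j}$, we find that $p^{R_j}$ converges uniformly to a limit satisfying \eqref{papprox}.

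For continuous $\psi$ with compact support, $\int\psi(z)\phi_r^z(y)\,dz\to\psi(y)$ uniformly as $r\to0$. Also $G_{r^4}u(t-r^4)(x)\to u(t,x)$. Hence the limit is the density of $u(t,x)$. Each $p^R$ is continuous in $(f,z)$, because the solution depends continuously on $f$ in $L^2(\P)$. This proves the continuity assertion. Finally, \eqref{pbound} follows by taking $R=t^{1/4}\wedge(C_0(1+[f]))^{-100}$.
\end{proof}

Positivity of the density is proved in Appendix \ref{apos}. We next bound products of kernels.

\begin{lem}\label{multi}
Let $R$ be small for $f$ and $R^4\le t\le2$. For $1\le i\le j$, let $x_i\in S^1$, $z_i\in\V$, $r_i\in[R^{7/4},R^{3/2}]$ and $\tau_i\in[0,r_i^4]$. Then
\[
\E_f\prod_{i=1}^j\phi^{z_i}_{r_i}\big(G_{\tau_i}u(t)(x_i)\big)
\le C_j\big(1+p_{t,x_1}(f,z_1)\big)\prod_{i=2}^j\Big[r_i^2\vee\big(R^2\wedge\min_{i'<i}|x_i-x_{i'}|\big)\Big]^{-3}.
\]
\end{lem}

\begin{proof}
Put $s=t-R^4$. By Lemma \ref{freeze}, we may replace $u$ by $v^{s,z_i}$ in the $i$-th factor. This costs a constant factor and an additive error $\err(R)$, which the right-hand side absorbs.

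Given $\F_s$, the new expectation is the joint density at $(z_1,\dots,z_j)$ of the Gaussian vectors $G_{\tau_i}v^{s,z_i}(t)(x_i)+\sigma(z_i)\xi_i$. Here the $\xi_i$ are independent, with covariances $a(r_i^4)\mathrm{Id}$. After multiplying the $i$-th vector by $\sigma(z_i)^{-1}$, each of the six coordinates has covariance matrix
\[
\Sigma=\mathrm{Cov}\big(G_{\tau_i}Z(R^4)(x_i)\big)_i+\mathrm{diag}\big(a(r_i^4)\big).
\]
Now $Z(R^4+\tau_i,x_i)-G_{\tau_i}Z(R^4)(x_i)$ is independent of $Z(R^4)$ and has variance at most $a(r_i^4)$. Therefore $\Sigma\ge j^{-1}\mathrm{Cov}(Z(R^4+\tau_i,x_i))_i$, and also $\Sigma\ge\mathrm{diag}(a(r_i^4))$. By \eqref{slnd}, the conditional variance of the $i$-th variable given the preceding ones is at least $c_j$ times the $i$-th bracket in the statement. This bounds the conditional densities for $i\ge2$.

By \eqref{heat} and \eqref{K}, the density of the first vector at $z_1$ is $\simeq_R\Phi^{z_1}_R(u(s),x_1)$ when $[u(s)]\le R^{-\kappa}$. Its expectation is thus at most $C(1+p_{t,x_1}(f,z_1))$, by \eqref{papprox}.
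\end{proof}

\section{Logarithmic asymptotics of the Green function}

Fix $z\in\V$ and integers $K\ge1$ and $n\ge20$. Put
\[
\ell=\log(1/\e),\qquad \e_k=\e^{k/K},\qquad r_0=(\log\ell)^{-1000},\qquad t_*=(\log\ell)^{-10}.
\]
We say that the string is \emph{at level $k$} when $D_z=\e_k$. Limits refer to $\e\to0$. A quantity is \emph{negligible} if it is $O(\ell^{-j})$ for every $j$.

Throughout this section the initial curve satisfies $[f]\le\log\ell$. For a suitable $C_1$, the complement of $\Omega_0=\{\|u\|\le C_1\log\ell\}$ has negligible probability. On $\Omega_0$, for $r\ge\e^2$,
\begin{equation}\label{osc}
\rho(t-t',x-x')\le r\quad\Longrightarrow\quad|u(t,x)-u(t',x')|\le\ell^{3/2}r.
\end{equation}
Every $R\le r_0^{3/5}$ is small for curves with seminorm at most $C_1\log\ell$. By \eqref{pbound}, $p_{t,x}(f,z)\le\ell^{o(1)}$ for $t_*/2\le t\le3$.

\subsection{Occupation of small balls}

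The following functional measures how much of a curve $g$ lies near $z$ at scale $r$:
\[
N_r(g)=4r^4\int_{S^1}\Phi_r^z(g,x)\,dx.
\]

\begin{lem}\label{occ}
There is an event $\Omega_1\subset\Omega_0$, whose complement has negligible probability, on which $N_r(u(t))\le\ell^{1/10}$ for all $t\in[t_*/2,2]$ and $r\in[\e\ell^{-2},r_0]$.
\end{lem}

\begin{proof}
Take $R=r^{3/5}$. Then
\[
r^4\int_{S^1}\big[r^2\vee(R^2\wedge|x|)\big]^{-3}dx\le C(1+r^4R^{-6})\le C.
\]
Lemma \ref{multi} therefore gives $\E_fN_r(u(t))^j\le C_j\ell^{o(1)}r^4$ for every $j$.

Choose $O(\ell^5)$ scales $r$ with successive ratios $1+\ell^{-4}$. For each of them, choose a time grid of mesh $(r\ell^{-4})^4$, which has $O(\ell^{16}r^{-4})$ points. By Markov's inequality with $j$ arbitrarily large, $N_r\le\ell^{1/10}/3$ on all these grids, except with negligible probability. On $\Omega_0$ this extends to all $(t,r)$ by \eqref{heat}, \eqref{osc} and \eqref{K} with $\lambda=\ell$.
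\end{proof}

The string is also unlikely to be close to two separated points at the same time.

\begin{lem}\label{overlap}
Suppose that $f$ is at distance at least $\ell^{-n}$ from $z$. If $\varrho\in[\e,\e_1]$ and $|z-z'|\ge\varrho\,e^{\ell/K}$, then
\[
\P_f\{D_z(t)\le\varrho\text{ and }D_{z'}(t)\le\varrho\text{ for some }t\le1\}
\]
is negligible.
\end{lem}

\begin{proof}
Put $r=\varrho\ell^2$, $h=|z-z'|^2\ell^{-4}$, and
\[
I=\int_{\ell^{-5n}}^2dt\iint_{|x-x'|\ge h}\phi_r^z(u(t,x))\,\phi_r^{z'}(u(t,x'))\,dx\,dx'.
\]
On $\Omega_0$, a time $t$ as in the statement exceeds $\ell^{-5n}$, and the two points of $S^1$ involved are at least $3h$ apart. By \eqref{osc}, we then have $I\ge c\varrho^8r^{-12}$. Lemma \ref{multi}, with $R=r^{3/5}$, and \eqref{pbound} give $\E_fI\le\ell^C(h^{-2}+r^{-18/5})$. So the probability of the event intersected with $\Omega_0$ is at most
\[
\ell^C\big((\varrho/|z-z'|)^4+\varrho^{2/5}\big),
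\]
which is exponentially small in $\ell$.
\end{proof}

\subsection{A law of large numbers over scales}

\begin{prop}\label{lln}
There is a deterministic function $e(\ell)=o(\ell)$ with the following property. For $\varrho\in[\e,\e_1]$, outside an event of probability $C\ell^{-3n}$, every $t\in[t_*,2]$ with $D_z(t)=\varrho$ satisfies
\[
\Big|\int_{\varrho\ell^{-2}}^{r_0}N_r(u(t))\frac{dr}r-\gamma_z\log\frac1\varrho\Big|\le e(\ell).
\]
\end{prop}

\begin{proof}
Put $\Lambda=\ell^{2n}$ and $\mathcal R=[\varrho\Lambda^2,\Lambda^{-100}]$. On $\Omega_1$, the scales outside $\mathcal R$ contribute $O(\ell^{1/10}\log\ell)$. For $r\in\mathcal R$ and a given time $t$, write
\[
r_-=r/\Lambda,\qquad r_+=r\Lambda^2,\qquad t_\pm=t-r_\pm^4.
\]

\medskip\noindent\textit{Step 1: Reduction to a fixed point.}
Take a grid in $[t_*,2]\times S^1$ of $\rho$-mesh $\varrho\ell^{-2}$. It has $O(\varrho^{-6}\ell^{12})$ points. On $\Omega_1$, if $D_z(t')=\varrho$, then a nearby grid point $(t,x)$ satisfies $|u(t,x)-z|\le2\varrho$. By \eqref{osc} and \eqref{K}, it also satisfies $N_r(u(t'))=N_r(u(t_-))+o(1)$, uniformly in $r\in\mathcal R$.

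Fix $(t,x)$ and introduce the measure
\[
\hat\P=\varrho^{-6}\1_{\{|u(t,x)-z|\le2\varrho\}}\,\P_f,
\]
whose mass is at most $\ell^{o(1)}$. It suffices to prove that on $\Omega_1$, outside a set of $\hat\P$-measure $C\ell^2\Lambda^{-2}$,
\begin{equation}\label{goal}
\int_{\mathcal R}\big(N_r(u(t_-))-\gamma_z\big)\frac{dr}r=o(\ell),
\end{equation}
with a deterministic error bound. Indeed, $\ell^{14}\Lambda^{-2}\le\ell^{-3n}$.

Let $H_s$ be the density of $\hat\P$ with respect to $\P_f$ on $\F_{t-s^4}$. Let $s\in[\varrho\Lambda,\Lambda^{-98}]$. If $s$ is small for $u(t-s^4)$, then Lemma \ref{dens} and \eqref{K} with $\lambda=\ell^3$ give
\begin{equation}\label{H}
H_s=(c_0+o(1))\,\Phi_s^z(u(t-s^4),x)+O(e^{-c\ell^6}),
\end{equation}
where $c_0$ is the volume of a ball of radius $2$. In all cases $H_s\le e^{6\ell}$.

Split $N_r(u(t_-))=N_r'+N_r''$, where $N_r'$ is the part of the integral over $|x'-x|\le\Lambda r^2$.

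\medskip\noindent\textit{Step 2: The distant part.}
Use \eqref{H} with $s=r_-$, and then Lemma \ref{multi} at time $t_-$ with $R=r^{3/5}$ and widths $r_-,r$. This yields
\[
\hat\E[N_r'';\Omega_0]\le\ell^{o(1)}r^4\int_{|y|>\Lambda r^2}(R^2\wedge|y|)^{-3}dy
\le\ell^{o(1)}(\Lambda^{-2}+r^{2/5})\le\ell^{o(1)}\Lambda^{-2}.
\]
Hence $\int_{\mathcal R}N_r''\,dr/r\le1$ on $\Omega_0$, outside a set of $\hat\P$-measure $\ell^2\Lambda^{-2}$.

\medskip\noindent\textit{Step 3: The conditional mean of the near part.}
Put $g=u(t_+)$ and consider the $\F_{t_+}$-measurable event
\[
\Gamma_r=\{[g]\le C_1\log\ell,\ \ |G_{r_+^4}g(x)-z|\le\ell^2r_+\}.
\]
By \eqref{osc}, it contains $\Omega_0$ up to a $\hat\P$-null set. On $\Gamma_r$ we have $\Phi^z_{r_+}(g,x)\ge e^{-C\ell^4}$. Thus errors of size $e^{-c\ell^6}$ or $\err(r_+)$ remain negligible after division by $H_{r_+}$.

Let $|x'-x|\le\Lambda r^2$ and $v=v^{t_+,z}$. Let $\xi_1,\xi_2$ be independent centered Gaussian vectors, independent of the noise, with covariances $a(r_-^4)\mathrm{Id}$ and $a(r^4)\mathrm{Id}$. Define
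\[
X=G_{r_-^4}v(t_-)(x)+\sigma(z)\xi_1,\qquad X'=G_{r^4}v(t_-)(x')+\sigma(z)\xi_2.
\]
On $\Gamma_r$, equation \eqref{H} and Lemma \ref{freeze} with $R=r_+$ show that
\[
\hat\E[\Phi_r^z(u(t_-),x')\mid\F_{t_+}]=\frac{\E_f[\Phi_r^z(u(t_-),x')H_{r_-}\mid\F_{t_+}]}{H_{r_+}}
\]
is, up to a negligible error, $1+o(1)$ times the conditional density of $X'$ at $z$ given $X=z$ and $\F_{t_+}$. Here we used that $X$ has density $\Phi^z_{r_+}(g,x)$ at $z$. On $\T$ we take the lift of $z$ nearest to $G_{r_+^4}g(x)$; the other lifts contribute $O(e^{-c/r_+^2})$.

We compute this conditional density. Given $\F_{t_+}$, the following facts hold.
\begin{itemize}
\item By \eqref{heat}, the mean of $X'-X$ is $O(\ell^2\Lambda r^2/r_+)=o(r)$.
\item The vector $X-v(t_-,x)$ has standard deviation $O(r_-)$. The pair $(v(t_-,x),X')$ has the law of $(v(t_-,x),v(t_-+r^4,x'))$. By \eqref{var}, the covariance of $X'-X$ is therefore $(1+o(1))V(r^4,x'-x)\,\sigma(z)\sigma(z)^{\sf T}$, where
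\[
V(\tau,y)=\tfrac12\E|y+\sqrt{2\tau}\,\xi|\asymp\sqrt\tau+|y|.
\]
\item The covariances of $X$ and $X'$ differ by $O(r^2)$, so $\mathrm{Cov}(X'-X,X)=O(\Lambda r^2)$. Conditioning on $X=z$ thus changes the mean of $X'-X$ by $O(\ell^2\Lambda r^2/r_+)=o(r)$, and its covariance by $O(\Lambda^2r^4/r_+^2)=o(r^2)$.
\end{itemize}
Consequently, uniformly on $\Gamma_r$,
\begin{equation}\label{cond}
\hat\E[\Phi_r^z(u(t_-),x')\mid\F_{t_+}]=\frac{1+o(1)}{|\det\sigma(z)|\,(2\pi V(r^4,x'-x))^3}.
\end{equation}
By scaling and \eqref{gamma}, $4r^4\int_\R(2\pi V(r^4,y))^{-3}dy=\gamma$.

Set $Y_r=N_r'\wedge\ell^{1/5}$. The part of $N_r'$ coming from $|x'-x|\le\ell^{1/10}r^2$ is at most $C\ell^{1/10}$, so it is a lower bound for $Y_r$. Integrating \eqref{cond} over this window and over the full one, we obtain
\[
\hat\E[Y_r\mid\F_{t_+}]=\gamma_z+o(1)\quad\text{on }\Gamma_r.
\]
Moreover, $Y_r$ is $\F_{t_-}$-measurable, and $Y_r=N_r'$ on $\Omega_1$.

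\medskip\noindent\textit{Step 4: Summation.}
Let $L=3\log\Lambda$. For $s\in[0,L)$, consider the scales $r_j=\Lambda^{-100}e^{-s-jL}$ in $\mathcal R$. There are at most $\ell/L$ of them, and $(r_{j+1})_+=(r_j)_-$. After centering by their conditional means, the $Y_{r_j}$ are therefore martingale differences bounded by $\ell^{1/5}$ under the normalized measure $\hat\P$. By Azuma's inequality, their sum is at most $\ell^{4/5}$ in absolute value, outside a set of $\hat\P$-measure $Ce^{-c\ell^{1/5}}$.

By Step 3, on $\Omega_1$ and outside this set, $\sum_j(Y_{r_j}-\gamma_z)=o(\ell/L)$. This sum is always bounded by $\ell^2$. By Fubini's theorem and Markov's inequality, the exceptional values of $s$ contribute at most $1$ to its integral over $[0,L)$, outside a set of negligible measure. That integral equals $\int_{\mathcal R}(Y_r-\gamma_z)\,dr/r$. Together with Step 2, this proves \eqref{goal}.
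\end{proof}

\subsection{The gambler's ruin formula}

Let $\chi$ be a continuous probability density supported in $B(z,\e^2)$. For $0\le t\le1$, define the Green function
\[
U_t(g)=\E_g\int_0^{1-t}\!\!\int_{S^1}\chi(u(s,x))\,dx\,ds.
\]
Then $U_1=0$, and $U_t(u(t))$ evolves as a continuous martingale as long as $D_z\ge\e$.

If $[g]\le C_1\log\ell$ and $g$ is at distance $D\ge\e$ from $z$, then
\begin{equation}\label{UN}
U_t(g)=(1+o(1))\int_{D\ell^{-2}}^{r_0\wedge(1-t)^{1/4}}N_r(g)\frac{dr}r+O(\ell^{o(1)}).
\end{equation}
An integral with reversed limits is read as zero. To check this, write $s=r^4$. Scales $r>r_0$ are bounded by \eqref{pbound}. For $D\ell^{-2}\le r\le r_0$, use Lemma \ref{dens} and \eqref{K} with $\lambda=\ell$. For smaller $r$, the curve $G_{r^4}g$ stays at distance $D/2$ from $z$, and Lemma \ref{dens} shows that the contribution is $o(1)$.

Let $\mathcal B$ be the event that one of the following three conditions fails on $[0,1]$. Here $e(\ell)=o(\ell)$ is enlarged as needed in the next proof.
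\begin{itemize}
\item[(B1)] $|U_t(u(t))-\gamma_zk\ell/K|\le e(\ell)$ whenever the string is at a level $k\in\{1,\dots,K\}$.
\item[(B2)] $U_t(u(t))<\ell^2$ whenever $D_z(t)\ge\e$.
\item[(B3)] $D_z(1)>\e_1$.
\end{itemize}
We call a curve $g$ \emph{regular} (for $z$) if it is at distance at least $\ell^{-n}$ from $z$ and
\[
[g]\le\log\ell,\qquad U_0(g)\le\ell^{1/4},\qquad \P_g(\mathcal B)\le\ell^{-2n}.
\]
Put $Y(g)=U_0(g)\1_{\{g\text{ is regular}\}}$, and
\[
F(f,z)=\int_1^2\!\!\int_{S^1}p_{t,x}(f,z)\,dx\,dt,\qquad
\bar F(f)=\int\chi(z')F(f,z')\,dz'=\E_fU_0(u(1)).
\]

\begin{prop}\label{reg}
If $[f]\le(\log\ell)^{2/3}$, then
\[
\P_f\{u(1)\text{ is not regular}\}\le C\ell^{-n},\qquad \E_fY(u(1))=\bar F(f)+o(1).
\]
For each $\delta_0>0$ and all large $\ell$, the zero curve is regular for every $z$ with $|z|\ge\delta_0$.
\end{prop}

\begin{proof}
Let $i\in\{1,2\}$. On $\Omega_0$, if $D_z(i)<\ell^{-n}$, then $|u(i,\cdot)-z|\le2\ell^{-n}$ on an interval of length $\ell^{-2n-1}$. By \eqref{pbound}, this has probability at most $\ell^{-3n}$.

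Outside an event of probability $C\ell^{-3n}$, we may thus assume that $\Omega_1$ occurs, that $D_z(1),D_z(2)\ge\ell^{-n}$, and that the conclusion of Proposition \ref{lln} holds for $\varrho=\e_1,\dots,\e_K$. Then no level is visited during $[2-\ell^{-5n},2]$. So, at the times when a level is visited, the cutoff caused by the time horizon in \eqref{UN} removes only $O(\ell^{1/10}\log\ell)$. It follows that (B1)--(B3) hold for the shifted interval $[1,2]$, and that $U_0(u(1))\le\ell^{1/4}$. Hence $\E_f\P_{u(1)}(\mathcal B)\le C\ell^{-3n}$. Markov's inequality and \eqref{mod} give the first assertion.

For the second, split $U_0(u(1))$ at the time lag $\ell^{-1/10}$. By \eqref{pbound}, the shorter lags have expectation $o(1)$, and the longer ones contribute at most $C\ell^{1/20}(1+[u(1)])^{600}$. By Cauchy--Schwarz, the latter has expectation $o(1)$ on the event that $u(1)$ is not regular.

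If $f=0$, then $\sup_{t\le t_*,x}|u(t,x)|=o(1)$ on $\Omega_0$. So before time $t_*$ no level is visited and $N_r\le1$ for $r\le r_0$. The first part of the proof now applies to $[0,1]$.
\end{proof}

For a regular initial curve $g$, set
\[
\zeta=\inf\{t:\P_g(\mathcal B\mid\F_t)\ge\ell^{-n}\}.
\]
Doob's inequality gives $\P_g\{\zeta\le1\}\le\ell^{-n}$.

\begin{prop}\label{ruin}
Let $g$ be regular.
\begin{itemize}
\item[\textnormal{(a)}] For $1\le k\le K$,
\[
\P_g\{\mathcal T(z,\e_k)\le1\}=(1+o(1))\frac{K\,U_0(g)}{k\ell\gamma_z}+O(\ell^{2-n}).
\]
\item[\textnormal{(b)}] Let $S<\zeta\wedge1$ be a stopping time at which the string is at level $k$, with $2\le k<K$. Given $\F_S$, level $k+1$ is reached before time $1$ with probability $k/(k+1)+o(1)$. Each of the levels $k\pm1$ is reached before the other, and before time $1$, with probability $\frac12+o(1)$.
\end{itemize}
The error terms are deterministic and uniform in $g$ and $S$.
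\end{prop}

\begin{proof}
In each case, stop $U_t(u(t))$ on reaching the levels in question, at time $1$, or when it reaches $\ell^2$. The stopped martingale is bounded by $\ell^2$, so the event $\mathcal B$ contributes $O(\ell^{2-n})$ to its conditional expectation.

Outside $\mathcal B$, the terminal value is $\gamma_zj\ell/K+o(\ell)$ if it is stopped at level $j$, and $0$ if it is stopped at time $1$. By (B3), the second case cannot occur in the two-sided exit problem. In (b), the conditions (B1) and (B2) hold at time $S$, since otherwise $\P_g(\mathcal B\mid\F_S)=1$. Optional stopping gives all the assertions.
\end{proof}

\section{Proof of Theorems \ref{t1} and \ref{t2} and Corollary \ref{c1}}

\begin{proof}[Proof of Theorem \ref{t1}]
For $T=1$, apply Proposition \ref{ruin}(a) with $K=1$ to the zero curve, which is regular by Proposition \ref{reg}. By Lemma \ref{dens}, $p_{t,x}$ is continuous, and it is bounded near $z\ne0$ uniformly in $t\le1$. Hence $U_0(0)\to\int_0^1\int_{S^1}p_{t,x}(z)\,dx\,dt$. For general $T$, multiply the time horizons $1,2,3$ in Sections 2 and 3 by $T$. This changes only the unspecified constants.
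\end{proof}

In the rest of the section, (P) holds and $\V=\T$. Fix $\theta,\eta>0$ and put $T=\lceil\theta\ell^2\rceil$. Let $i_*$ be the first integer $i\ge0$ for which
\[
[u(i)]>(\log\ell)^{2/3}\quad\text{or}\quad
\sup_{z\in\T}\Big|\sum_{j\le i}F(u(j),z)-2\pi m(z)(i+1)\Big|>\eta\ell^2.
\]
This stopping time does not depend on $z$. By Lemma \ref{erg}, almost surely $i_*>T$ for all large $\ell$. We call $[i,i+1]$ the $i$-th \emph{block}, and apply the notation of Section 3 to it after a time shift.

We begin with the estimate behind the upper bounds.

\begin{thm}\label{upper}
There is a constant $C$, independent of $\eta$, such that for all large $\ell$ and all $z$,
\[
\P\{\mathcal T(z,\e)>T,\ i_*>T\}\le\e^{\theta w(z)-C\eta}.
\]
\end{thm}

\begin{proof}
Take $K=1$. Let $h_i$ be the conditional probability, given $\F_i$, that $D_z\le\e$ at some time in block $i$. Since $(1-h)e^h\le1$,
\[
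\E\Big[\1_{\{\mathcal T(z,\e)>T\}}\exp\sum_{1\le i<T}h_i\Big]\le1.
\]
By Proposition \ref{ruin}(a), $h_i\ge(1-o(1))Y(u(i))/(\gamma_z\ell)-C\ell^{2-n}$.

As $0\le Y\le\ell^{1/4}$, Azuma's inequality shows that $\sum_iY(u(i))$ differs from $\sum_i\E[Y(u(i))\mid\F_{i-1}]$ by at most $\ell^{1.9}$, except with probability $2\exp(-c\ell^{1.3})$. On $\{i_*>T\}$, Proposition \ref{reg} and the continuity of $m$ show that the latter sum is at least $2\pi m(z)T-C\eta\ell^2$. Outside the exceptional event we thus have $\sum h_i\ge(\theta w(z)-C\eta)\ell$, and the claim follows.
\end{proof}

The next result provides the late points.

\begin{thm}\label{lower}
Let $A\subset\T\setminus\{0\}$ be compact, and let $\theta\max_Aw<\beta<\delta$. For each $\e$, let $\nu$ be a finitely supported probability measure on $A$ such that $\nu(B(z,r))\le Cr^\delta$ for all $z$ and all $r\ge\e$. If $\eta$ is small enough, then
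\[
\P\Big\{\nu\{z:\mathcal T(z,\e)>T\}<\tfrac12\e^\beta,\ i_*>T\Big\}\le C\ell^{-1/2}.
\]
\end{thm}

\begin{proof}
Fix an integer $k_0\ge2$ such that
\begin{equation}\label{k0}
(k_0-1)(\delta-\beta)>10\beta.
\end{equation}
The parameters $K>k_0+1$ and $\eta$ are chosen in Step 3. Let $J=\lceil C_2\log\ell\rceil$. The constant $C_2$, and then $n$, are chosen in Step 2 in terms of $K$. We consider only the blocks $0\le i<i_*\wedge T$.

\medskip\noindent\textit{Step 1: A change of measure.}
Fix $z\in A$ and a block for which $u(i)$ is regular. From its first visit to level $k_0+1$, cut the path in this block into \emph{steps}. A step from level $k$, with $k_0<k<K$, lasts until level $k-1$ or $k+1$ is reached. A step from level $k_0$ lasts until level $k_0+1$ is reached. The procedure stops at level $K$ or at the end of the block. A step is \emph{controlled} if it is among the first $J$ steps of the block and begins before $\zeta$ and before the block ends.

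For $k_0<k<K$, put
\[
q_k^\pm=\frac{K-k\mp1}{2(K-k)}.
\]
A controlled step from such a level $k$, starting at time $S$, receives the weight
\[
\frac{q_k^\pm}{\P\{\text{the step ends at level }k\pm1\mid\F_S\}}
\]
if it ends at level $k\pm1$, and the weight $0$ if the block ends first. All other steps have weight $1$. Each weight has conditional mean $1$. By Proposition \ref{ruin}(b), the displayed weight equals $(2+o(1))q_k^\pm\le3$.

Let $M_i(z)\le3^J$ be the product of the weights in block $i$, with $M_i(z)=1$ in all other blocks. Let $M(z)=\prod_iM_i(z)$, and let $M^{(k)}(z)$ be the product, over all blocks, of the weights of steps from level $k$. Define the probability measure $\Q_z=M(z)\P$.

Under $\Q_z$, controlled steps from levels $k>k_0$ have exactly the transition probabilities $q_k^\pm$. The first arrival at level $k_0+1$ in a block, and the steps from level $k_0$, have the same conditional laws as under $\P$.

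\medskip\noindent\textit{Step 2: No block fails.}
Say that a block \emph{fails} if its initial curve is not regular, if $\zeta$ occurs in it, or if it contains more than $J$ steps.

We have $q_k^-\ge\frac12$. By Proposition \ref{ruin}(b), a controlled step from level $k_0$ is the last one of its block with probability $1/(k_0+1)+o(1)$. So under $\Q_z$, any $K$ consecutive controlled steps have conditional probability at least $c_K>0$ of ending the procedure. For large $C_2$, the probability that more than $J$ steps begin before $\zeta$ is therefore at most $\ell^{-4}$.

By Proposition \ref{reg} and the definition of $\zeta$, the other two causes of failure have $\Q_z$-probability at most $C3^J\ell^{-n}$ per block. Choose $n$ so that this is at most $\ell^{-4}$. Then the $\Q_z$-probability that some block fails is $O(\ell^{-2})$.

Since $q_{K-1}^+=0$, we also have the following implication:
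\begin{equation}\label{avoid}
\text{no block fails,}\quad M(z)>0,\quad i_*>T\quad\Longrightarrow\quad\mathcal T(z,\e)>T.
\end{equation}

\medskip\noindent\textit{Step 3: The size of the density.}
An \emph{excursion} is a sequence of steps that begins with an arrival at level $k_0+1$, either the first in its block or one from level $k_0$, and ends on reaching level $k_0$. Let $X_i\le J+1$ count the excursions in block $i$ that begin at the first arrival or at the end of a controlled step. In a block that does not fail, this counts them all.

By Proposition \ref{ruin}, each excursion is followed by another counted one with conditional probability at most $k_0/(k_0+1)+o(1)$. Hence
\[
\E^{\Q_z}[X_i\mid\F_i]\le(1+o(1))\frac{K\,Y(u(i))}{\gamma_z\ell}+C\ell^{2-n}.
\]
The factor $M_{i-1}(z)$ differs from $1$ only if level $k_0+1$ is reached from a regular curve in block $i-1$. This has conditional probability $O(\ell^{-3/4})$ under both measures. As $Y\le\ell^{1/4}$, we get
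\[
\E^{\Q_z}[Y(u(i))\mid\F_{i-1}]\le\bar F(u(i-1))+o(1),\qquad 1\le i\le i_*\wedge T.
\]
By Azuma's inequality and the definition of $i_*$, it follows that $\sum_iY(u(i))\le2\pi m(z)T+C\eta\ell^2$, except with negligible $\Q_z$-probability.

Next, with $\lambda=\eta/(J+1)$, the process
\[
\exp\Big(\lambda\sum_i\big(X_i-(1+\eta)\E^{\Q_z}[X_i\mid\F_i]\big)\Big)
\]
is a supermartingale. Therefore, again except with negligible probability,
\begin{equation}\label{count}
\sum_iX_i\le K\ell\,(\theta w(z)+C\eta),
\end{equation}
where $C$ does not depend on $K$ or $\eta$.

Up to the first failure, the level sequences of the excursions can be realized as an initial segment of an i.i.d.\ sequence of excursions of the finite Markov chain $(q_k^\pm)$. This chain is reversible, with conductance $(K-k)(K-k-1)$ on the edge $\{k,k+1\}$. So an excursion makes on average
\[
\frac{2(K-k)^2}{(K-k_0)(K-k_0-1)}
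\]
steps from level $k$. Furthermore,
\[
\sum_\pm q_k^\pm\log(2q_k^\pm)\le\frac{1+(K-k)^{-2}}{2(K-k)^2}.
\]
Choose $K$ large and $\eta$ small, so that
\[
\frac{K^2(\theta\max_Aw+C\eta)}{(K-k_0)(K-k_0-1)}<\beta.
\]
Apply Kolmogorov's maximal inequality to the i.i.d.\ excursions, with deviation $\ell^{3/4}$, and use \eqref{count}. With $\Q_z$-probability $1-O(\ell^{-1/2})$, there are $O(\ell)$ steps in all, so the factors $1+o(1)$ in the weights contribute $e^{o(\ell)}$, and
\begin{equation}\label{barrier}
M^{(k)}(z)\le\exp\Big(\frac{\beta\ell}K\big(1+(K-k)^{-2}\big)\Big),\qquad k_0<k<K.
\end{equation}
Let $\mathcal G_z$ be the event that no block fails and \eqref{barrier} holds. We have proved that $\Q_z(\mathcal G_z)\ge1-C\ell^{-1/2}$. On $\mathcal G_z$, the product of any $j$ of the factors $M^{(k)}(z)$ is at most $e^{\beta\ell(j+2)/K}$. In particular, $M(z)\le e^{\beta\ell}$ there.

\medskip\noindent\textit{Step 4: Two points.}
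We first explain how Lemma \ref{overlap} is used. In a given block, let $M'$ be the product of the weights for $z$ of the steps from some set of levels, and let $M''$ be a similar product for $z'$. Each weight is decided during its own step, so the continuous martingales $\E[M'\mid\F_t]$ and $\E[M''\mid\F_t]$ vary only during these steps.

Suppose that two such steps can be in progress together only at times when $D_z\vee D_{z'}\le\varrho$, where $\varrho$ is as in Lemma \ref{overlap}. Until the first such time, the two martingales have zero covariation. Since both are bounded by $3^J$, that lemma gives
\begin{equation}\label{orth}
\E[M'M''\mid\F_i]\le1+\ell^{-3}.
\end{equation}
This also holds if $u(i)$ is not regular for $z$, because then $M'=1$. Multiplying over the blocks gives a total factor of at most $1+C/\ell$.

If $|z-z'|>\e_{k_0-1}$, apply \eqref{orth} to all the weights, with $\varrho=\e_{k_0}$. We obtain
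\begin{equation}\label{far}
\E[M(z)M(z')]\le1+C/\ell.
\end{equation}

Now suppose that $\e_{j+1}<|z-z'|\le\e_j$ with $k_0-1\le j<K$. For $z$, keep the levels $k\le j-2$ and $k\ge j+3$. For $z'$, keep the levels $k\ge j+3$. During a step for $z$ from a level $k\le j-2$, we have
\[
D_{z'}\ge\e_{j-1}-\e_j>\e_{j+2},
\]
so no retained step for $z'$ is in progress. Two steps from levels $k\ge j+3$ can overlap only when $D_z\vee D_{z'}\le\e_{j+2}$. Thus \eqref{orth} applies to the retained weights; it is trivial if none is retained for $z'$.

We have omitted at most four levels for $z$ and at most $j+2$ for $z'$. Bounding these by \eqref{barrier} gives
\begin{equation}\label{near}
\E[M(z)M(z');\mathcal G_z\cap\mathcal G_{z'}]\le2\exp\big(\beta\ell(j+10)/K\big).
\end{equation}
For $|z-z'|\le\e$, the same bound holds with $j=K$, since $M(z')\le e^{\beta\ell}$ on $\mathcal G_{z'}$.

\medskip\noindent\textit{Step 5: The second moment.}
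Let $\mathcal Z=\int M(z)\1_{\mathcal G_z}\,\nu(dz)$. By Step 3, $1-C\ell^{-1/2}\le\E\mathcal Z\le1$. By \eqref{far}, \eqref{near} and the hypothesis on $\nu$,
\[
\E\mathcal Z^2\le1+\frac C\ell+C\sum_{j=k_0-1}^K\exp\Big(\frac\ell K\big(\beta(j+10)-\delta j\big)\Big).
\]
The sum is exponentially small by \eqref{k0}. Hence $\P\{\mathcal Z<\frac12\}\le C\ell^{-1/2}$. On $\{i_*>T\}$, \eqref{avoid} and the bound on $M(z)$ give $\mathcal Z\le e^{\beta\ell}\,\nu\{z:\mathcal T(z,\e)>T\}$. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
All the quantities involved are monotone in $\e$ and in time. It therefore suffices to argue along sequences $\ell_j=(1+s)^j$, with $s>0$ arbitrarily small. Negative powers of $\ell$ are summable along such sequences, and almost surely $i_*>T$ eventually. So the Borel--Cantelli lemma applies to the estimates below.

(c) Let $\theta\min_Aw>\overline{\dim}_{\rm M}A$. Apply Theorem \ref{upper}, with small $\eta$, to the points of a maximal $\e$-separated subset of $A$. A union bound shows that eventually $\sup_A\mathcal T(\cdot,2\e)\le T$.

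Conversely, let $\theta\max_Aw<\beta<\delta<\dim_{\rm H}A$. By Frostman's lemma, some compact subset of $A\setminus\{0\}$ carries a probability measure that gives mass at most $Cr^\delta$ to every ball of radius $r$. Move this mass to the nearest points of a maximal $\e$-separated subset, and apply Theorem \ref{lower}. Eventually $\sup_A\mathcal T(\cdot,\e)>T$.

(a) Apply the upper bound of (c) to $\T$, and the lower bound to small closed balls on which $w$ is close to $w_*$.

(b) For the upper bound, integrate Theorem \ref{upper} over $z$ and use Markov's inequality. For the lower bound, let $\theta w_*<\beta<6$, and choose a closed ball $A$, with $0\notin A$, on which $\theta w<\beta$. Apply Theorem \ref{lower} with $\delta=6$ and with $\nu$ uniform on a maximal $\e$-separated subset of $A$. It yields at least $c\e^{\beta-6}$ points of this subset with $\mathcal T(z,\e)>T$. The open balls of radius $\e/2$ around them are disjoint, and $\mathcal T(\cdot,\e/2)>T$ on each. Their total volume is at least $c\e^\beta$. Let $\beta\downarrow\theta w_*$.
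\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
(a) Fix $t>0$, and let $h_i$ be as in the proof of Theorem \ref{upper}. By Proposition \ref{reg} and Lemma \ref{erg}, with probability tending to one, all the curves $u(i)$ with $i\le t\ell$ are regular. Then $\max_ih_i=O(\ell^{-3/4})$.

The martingale part of $\sum_{i\le t\ell}Y(u(i))$ has variance $O(\ell^{3/2})$. So Propositions \ref{reg} and \ref{ruin}(a), together with Lemma \ref{erg}, give $\sum_{i\le t\ell}h_i\to tw(z)$ in probability. By the Poisson limit theorem for adapted events \cite{Freedman}, the number of these blocks in which the ball is hit converges in law to a Poisson variable with mean $tw(z)$. Hence $\P\{\mathcal T(z,\e)>t\ell\}\to e^{-tw(z)}$.

(b) If $O\ne\T$, then $\min_{\T\setminus O}w>w_*$. Compare Theorem \ref{t2}(a) with Theorem \ref{t2}(c) for $A=\T\setminus O$.
\end{proof}

\appendix
\section{Appendix}

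\subsection{Estimates for the linear equation}

The covariance of $Z(t,x)$ and $Z(t',x')$ is $\frac12\int_{|t-t'|}^{t+t'}G_s(x-x')\,ds$. Let $G^{\R}$ be the heat kernel on the line. For $\sqrt\tau+|y|\le\sqrt t\le1$, it follows that
\begin{equation}\label{var}
\Var\big(Z(t+\tau,x+y)-Z(t,x)\big)=V(\tau,y)+O\Big(\frac{\tau+y^2}{\sqrt t}\Big),
\end{equation}
where
\[
V(\tau,y)=\int_0^\tau G_s^\R(0)\,ds+\int_\tau^\infty\big(G^\R_s(0)-G^\R_s(y)\big)\,ds=\tfrac12\E|y+\sqrt{2\tau}\,\xi|.
\]
The last equality holds because both sides equal $|y|/2$ at $\tau=0$ and have $\tau$-derivative $G^\R_\tau(y)$.

Next, if $0<h\le1$ and $t\ge h^2$, then
\begin{equation}\label{slnd}
\Var\big(Z(t,x)\mid Z(t',x'):t'\ge0,\ |x'-x|\ge h\big)\ge ch.
\end{equation}
Indeed, rescale a fixed smooth bump to a function $\psi$ with $\psi(t,x)=1$, supported in $(t-h^2,t+h^2)\times(x-h,x+h)$. Let $X$ be the Wiener integral of $(\partial_t-\Delta_x)\psi$. Then $\Var X\le C/h$ and $\mathrm{Cov}(X,Z(\cdot,\cdot))=\psi$. Thus $X$ is orthogonal to the conditioning variables and has covariance $1$ with $Z(t,x)$. The Cauchy--Schwarz inequality gives \eqref{slnd}.

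\subsection{Positivity of the density}\label{apos}

Fix $f,t,x$ and $z\in\R^6$; the constants here may depend on them. Put $y(s)=G_{t-s}u(s)(x)$ and $A(s)=a(t-s)$. Then $y$ is an It\^o process with bounded drift, and its quadratic variation is at most $C|dA|$. On $[0,t-R^4]$, add to the noise the Girsanov drift
\[
k(s,x')=\sigma(u(s,x'))^{-1}\,G_{t-s}(x-x')\,\frac{z-y(s)}{A(s)},
\]
and call the resulting measure $\Q$. Since $|A'(s)|=\|G_{t-s}\|_{L^2}^2$, the process $y$ acquires the drift $(z-y)|dA|/A$. Under $\Q$, the process $(y-z)/A$ is therefore a martingale with quadratic variation at most $C|dA|/A^2$, plus a bounded term.

Hence $\E^\Q|y(s)-z|^2\le CA(s)$, and the relative entropy of $\Q$ is at most $C\int|dA|/A\le C\log(1/R)$. For large $C'$, the event $E=\{|y(t-R^4)-z|\le C'R\}$ has $\Q(E)\ge\frac12$. The entropy inequality
\[
\Q(E)\log\frac1{\P_f(E)}\le C\log\frac1R+\log2
\]
gives $\P_f(E)\ge R^C$ for small $R$. So the right-hand side of \eqref{papprox} is at least $R^C$. This exceeds $\err(R)$ for small $R$, whence $p_{t,x}(f,z)>0$.

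\subsection{Ergodicity}\label{aerg}

\begin{lem}\label{erg}
Assume \textnormal{(H)} and \textnormal{(P)}. The string has a unique invariant probability measure $\mu$ on $C(S^1;\R^6)/\Z^6$. Its one-point marginal has a continuous positive density $m$. Almost surely, $[u(j)]=O(\sqrt{\log j})$ and
\[
\lim_{j\to\infty}\ \sup_{z\in\T}\Big|\frac1j\sum_{i<j}F(u(i),z)-2\pi m(z)\Big|=0.
\]
\end{lem}

\begin{proof}
Put $v_i=u(i+1)-G_1u(i)$. Given $\F_i$, the seminorm $[v_i]$ has uniformly sub-Gaussian tails. Since $[G_tf]\le Ce^{-t}[f]$, we have $[u(j)]\le C\sum_{i<j}e^{-(j-i)}[v_i]$. This gives the growth bound. With the martingale law of large numbers, it also gives
\begin{equation}\label{mom}
\limsup_{j\to\infty}\frac1j\sum_{i<j}[u(i)]^q<\infty\quad\text{a.s., for every }q.
\end{equation}
The sets $\{[f]\le C\}$ are compact modulo $\Z^6$, so the empirical measures of the chain $(u(i))$ are almost surely tight. The chain is Feller. Applying the martingale law of large numbers to a countable determining family of test functions, we see that every limit point is invariant for the chain.

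For uniqueness, start $u$ from $f$ and $\tilde u$ from $\tilde f$ with the same noise, and add the drift $\lambda(u-\tilde u)$ to the equation for $\tilde u$. The function $\psi(t)=\sup_x\E|u(t,x)-\tilde u(t,x)|^2$ satisfies
\[
\psi(t)\le Ce^{-2\lambda t}\sup|f-\tilde f|^2+C\int_0^te^{-\lambda(t-s)}\big(1+(t-s)^{-1/2}\big)\psi(s)\,ds.
\]
For large $\lambda$, this implies $\psi(t)=O(e^{-t})$. Thus $u(j)-\tilde u(j)\to0$ in $L^2(S^1)$ almost surely. Moreover, the noise shift $\lambda\sigma(\tilde u)^{-1}(u-\tilde u)$ is almost surely square integrable on $\R_+\times S^1$. By Girsanov's theorem, the law of $\tilde u$ is absolutely continuous with respect to $\P_{\tilde f}$.

Choose $f$ and $\tilde f$ typical for two ergodic invariant measures of the chain. By Birkhoff's theorem, these measures agree on bounded functions that are Lipschitz for the quotient $L^2$ distance. Hence they coincide. The chain therefore has a unique invariant measure $\mu$, and the empirical measures converge to it.

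By uniqueness, $\mu$ is invariant under the continuous-time evolution and under rotations of $S^1$. By \eqref{mom}, $[f]$ has all moments under $\mu$. So $m(z)=\int p_{t,x}(f,z)\,\mu(df)$ does not depend on $(t,x)$, and it is continuous and positive by Lemma \ref{dens} and Appendix \ref{apos}. Finally, $F$ is uniformly continuous on each set $\{[f]\le C\}\times\T$ and grows at most polynomially in $[f]$. Together with \eqref{mom}, this gives the uniform limit.
\end{proof}

\end{document}
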